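\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathcal{F}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\STD}{STD}
\DeclareMathOperator{\fac}{fac}

\begin{document}

\title[Bounded turning trees and free spaces isomorphic to $L^1$]{Bounded turning trees and Lipschitz free spaces isomorphic to $L^1$}
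\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lipschitz free space of every separable bounded turning tree is isomorphic to an $L^1$-space, and that every bounded turning tree has Lipschitz dimension $1$. No doubling condition is needed, which settles two questions of Freeman and Gartland. We then use bounded turning trees to determine all infinite separable metric spaces whose free space is isomorphic to an $L^1$-space: they are exactly the spaces that embed stochastically into trees. This answers a question of Baudier and Schlumprecht. The equivalence holds with polynomial bounds, and in that form it also applies to finite spaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a \emph{metric tree} we mean a metric space $T$, with more than one point, in which any two distinct points $x,y$ are the endpoints of a unique arc $[x,y]$. We do not require compactness. The tree is \emph{$B$-bounded turning} if $\diam[x,y]\le B\,d(x,y)$ for all $x,y\in T$. A compact, doubling, bounded turning tree is called a \emph{quasiconformal (QC) tree}.

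Freeman and Gartland \cite{FG1} proved that a QC tree has Lipschitz free space isomorphic to an $L^1$-space and has Lipschitz dimension $1$. In \cite{FG2} they extended both statements to finite unions and quotients of QC trees. Their proofs pass through the decomposition into arcs of \cite{DEV}, which depends on the doubling property. They asked whether this property can be dropped, for arcs in the first statement and for trees in the second \cite[Questions 2 and 1]{FG1}.

We remove the doubling assumption from both statements, for all trees. We then show that the resulting theorem leads to a description of every separable metric space whose free space is isomorphic to an $L^1$-space.

\subsection{Lipschitz Free Spaces of Bounded Turning Trees}
Let $X$ be a metric space with a basepoint, and let $\Lip_0(X)$ be the Banach space of real Lipschitz functions vanishing there. The \emph{Lipschitz free space} $\F(X)$ is the closed span of the evaluations $\delta_x$ in $\Lip_0(X)^*$; see \cite{Weaver}. We work with two constants.

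The \emph{factorization constant} $\fac(X)$ is the infimum of $\|U\|\|V\|$ over all measure spaces $Z$ and operators $U:\F(X)\to L^1(Z)$, $V:L^1(Z)\to\F(X)$ with $VU=\mathrm{id}$. It is finite exactly when $\F(X)$ is isomorphic to a complemented subspace of an $L^1$-space.

A \emph{tree pseudometric} is a pseudometric induced by a map into an $\R$-tree. The \emph{stochastic tree distortion} $\STD(X)$ is the infimum of those $D$ for which every finite $A\subset X$ carries a random tree pseudometric $\tau$ with
\[
\tau(x,y)\ge d(x,y)\quad\text{and}\quad \E\,\tau(x,y)\le D\,d(x,y)\qquad(x,y\in A).
\]
We say that $X$ \emph{embeds stochastically into trees} if $\STD(X)<\infty$. We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$.

\begin{thm}\label{T:trees}
Let $T$ be a $B$-bounded turning tree. Then $\STD(T)\lesssim B$. If $T$ is separable, then $\fac(T)\lesssim B$, and $\F(T)$ is isomorphic to $\ell^1$ if the completion of $T$ is purely $1$-unrectifiable and to $L^1([0,1])$ otherwise. In both estimates the linear dependence on $B$ is optimal.
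\end{thm}

Here \emph{purely $1$-unrectifiable} means that the space contains no bi-Lipschitz copy of a subset of $\R$ of positive measure.

\subsection{Free Spaces Isomorphic to $L^1$}
It is well known that a stochastic embedding of a finite space into trees yields an embedding of its free space into $L^1$; see for example \cite{BMSZ}. Gartland \cite[Theorem A]{Gartland} proved that an infinite proper space admitting a stochastic embedding into an $\R$-tree has free space isomorphic to $L^1([0,1])$ or $\ell^1$. Baudier and Schlumprecht asked whether $\F(X)$ can be isomorphic to $\ell^1$ when $X$ does not embed stochastically into trees. The question appears as \cite[Question 1.2]{MT} and is listed as open in \cite{AM}. Our main result shows that it cannot.

\begin{thm}\label{T:main}
For every separable metric space $X$ with at least two points,
\begin{equation}\label{E:main}
\fac(X)\lesssim\STD(X)\lesssim\fac(X)^3\log(2\fac(X)).
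\end{equation}
If $X$ is infinite, the following are equivalent.
\begin{enumerate}
\item $\F(X)$ is isomorphic to $L^1([0,1])$ or to $\ell^1$.
\item $\F(X)$ is isomorphic to a complemented subspace of an $L^1$-space.
\item $X$ embeds stochastically into trees.
\end{enumerate}
\end{thm}

The equivalence of (1) and (2) is due to Gartland \cite{Gartland}, and the first inequality in \eqref{E:main} is a version of his theorem without properness. The new content is the second inequality. It requires no dimension hypothesis, which matters because the spaces in question may have infinite Nagata dimension \cite{AM}. For finite spaces, \eqref{E:main} solves the complemented version of \cite[Problem 2.6]{DKO}, which asks for a metric condition equivalent to $\F(X)$ being close to $\ell^1_n$.

\begin{cor}\label{C:stable}
Suppose $\F(X)$ is isomorphic to $L^1([0,1])$ or to $\ell^1$. Then one of these two isomorphisms also holds for the free space of
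\begin{enumerate}
\item every infinite subset of $X$, and
\item $(X,\psi\circ d)$, for every continuous, concave, nondecreasing function $\psi:[0,\infty)\to[0,\infty)$ vanishing exactly at $0$.
\end{enumerate}
\end{cor}

The proof of Theorem \ref{T:main} has two halves. From a factorization through $L^1$ we build a random tree in which the \emph{diameter} of the path from $x$ to $y$ is comparable to $d(x,y)$ on average (Section \ref{S:cuts}). This is in effect a random bounded turning tree. The construction behind Theorem \ref{T:trees} then converts diameter into length (Section \ref{S:trees}).

\subsection{Lipschitz Dimension of Bounded Turning Trees}
An \emph{$r$-chain} is a finite sequence whose consecutive terms are at distance at most $r$. A map $f:X\to\R^n$ is \emph{$Q$-light} if, whenever $\diam E\le r$, every $r$-chain in $f^{-1}(E)$ has diameter at most $Qr$. The \emph{Lipschitz dimension} of $X$, introduced in \cite{CK}, is the least $n$ for which there is a Lipschitz map $X\to\R^n$ that is $Q$-light for some $Q$.

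\begin{thm}\label{T:dim}
Every $B$-bounded turning tree admits a $16B$-Lipschitz, $32(1+32B^2)$-light map into $\R$. In particular, its Lipschitz dimension is $1$.
\end{thm}

For arcs, the statement about dimension is a theorem of Freeman \cite{Freeman}.

\section{Preliminaries}

\subsection{Results Used Without Proof}
We use two standard facts. First, each $e\in\F(X)$ with $\|e\|\le1$ can be written as
\begin{equation}\label{E:molecules}
e=\sum_n a_n\frac{\delta_{u_n}-\delta_{v_n}}{d(u_n,v_n)},\qquad a_n\ge0,\quad\sum_na_n\le2.
\end{equation}
Second, every finite-dimensional subspace of an $L^1$-space lies in the span of finitely many unit vectors $b_j$ satisfying $\sum|a_j|\le2\|\sum a_jb_j\|$ for all scalars $a_j$. We also need two theorems.

\begin{theorem}[\cite{Matousek}]\label{T:ext}
There is an absolute constant $C_0$ such that every $1$-Lipschitz map from a subset of an $\R$-tree into a Banach space has a $C_0$-Lipschitz extension to the whole tree.
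\end{theorem}

\begin{theorem}[{\cite[Theorem 2.2]{Gartland}}]\label{T:Gartland}
Let $X$ be infinite and separable with $\fac(X)<\infty$. Then $\F(X)$ is isomorphic to $\ell^1$ if the completion of $X$ is purely $1$-unrectifiable, and to $L^1([0,1])$ otherwise.
\end{theorem}

A \emph{Poisson process} $\Pi$ of intensity $\nu$ on a finite set $\Omega$ is a random multiset in which the multiplicities of the points $\omega$ are independent Poisson variables of means $\nu(\omega)$. We use the Mecke formula \cite[Theorem 4.1]{LP}: for $F\ge0$,
\[
\E\sum_{\omega\in\Pi}F(\omega,\Pi-\omega)=\sum_{\omega\in\Omega}\nu(\omega)\,\E F(\omega,\Pi),
\]
where $\Pi-\omega$ is $\Pi$ with one copy of $\omega$ removed.

\subsection{Labelled Trees}
\begin{definition}
A \emph{labelled tree} is a finite combinatorial tree whose vertices carry labels in a metric space. For vertices $u,v$, we let $\rho(u,v)$ be the diameter of the set of labels on the path $[u,v]$.

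The tree is \emph{over} a finite metric space $A$ if its labels lie in $A$ and each $x\in A$ has a distinguished vertex labelled $x$. Identifying $x$ with this vertex, we regard $\rho$ as a metric on $A$. It satisfies $d\le\rho\le\diam A$.
\end{definition}

The function $\rho$ obeys the triangle inequality and does not increase on passing to a subpath. For a given $A$, only finitely many metrics $\rho$ arise.

Let $T$ be a $B$-bounded turning tree. Call a finite set $A\subset T$ \emph{full} if it contains the branch points of $\bigcup_{x,y\in A}[x,y]$. Every finite set lies in a full one. A full set is the vertex set of a labelled tree over $A$ in the obvious way, and then
\begin{equation}\label{E:full}
d\le\rho\le Bd.
\end{equation}

\subsection{From Random Trees to $L^1$}
\begin{proposition}\label{P:easy}
If $X$ is separable, then $\fac(X)\le C_0\STD(X)$.
\end{proposition}

\begin{proof}
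Let $D>\STD(X)$, and let $Q=\{x_0,x_1,\dots\}$ be dense in $X$, with $x_0$ the basepoint. By the four-point condition, the tree pseudometrics $\tau\ge d$ on $Q$ form a closed subset $\mathcal T$ of $[0,\infty)^{Q\times Q}$. For each $n$, take a random tree pseudometric on $\{x_0,\dots,x_n\}$ witnessing $D$, and extend it by zero. The resulting laws are tight by Markov's inequality. A weak limit point is a probability $\P$ on $\mathcal T$ with $\E\tau\le Dd$.

Put $g_{mn}(\tau)=\frac12(\tau(x_0,x_m)+\tau(x_0,x_n)-\tau(x_m,x_n))$. Apply Theorem \ref{T:ext} to the map $x\mapsto\delta_x$ and the $\R$-tree spanned by $(Q,\tau)$. This gives $C_0$-Lipschitz curves $h_m^\tau:[0,\infty)\to\F(X)$ with
\[
h^\tau_m(0)=0,\qquad h^\tau_m(g_{mm})=\delta_{x_m},\qquad h^\tau_m=h^\tau_n\ \text{ on }[0,g_{mn}].
\]
These conditions define a closed subset of $\mathcal T\times C([0,\infty),\F(X))^\N$, which is a Polish space. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kechris}, the curves may be chosen to depend $\P$-measurably on $\tau$.

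Let $Z=\mathcal T\times\N\times(0,\infty)$, with the product of $\P$, counting measure and Lebesgue measure. For $f\in\Lip_0(X)$, the function $(\tau,m,t)\mapsto\frac{d}{dt}\langle f,h_m^\tau(t)\rangle$ is bounded by $C_0\|f\|$. Integration against it defines an operator $V:L^1(Z)\to\Lip_0(X)^*$ with $\|V\|\le C_0$. The indicator of $E\times\{m\}\times(a,b)$ is sent to the Bochner integral $\int_E(h_m^\tau(b)-h_m^\tau(a))\,d\P$. Hence $V$ takes values in $\F(X)$.

Finally, with the convention $\max\emptyset=0$, set
\[
Z_n=\Big\{(\tau,m,t):\max_{l<m}g_{lm}(\tau)<t<g_{mn}(\tau)\Big\}.
\]
For fixed $\tau$, interpret $(m,t)$ as the point of the arc $[x_0,x_m]$ at distance $t$ from $x_0$. Then $Z_n$ parametrizes the arc $[x_0,x_n]$ up to finitely many points, each point being recorded with the first index $m$ whose arc contains it. Therefore $\|1_{Z_n}-1_{Z_l}\|_1=\E\tau(x_n,x_l)$ and $V1_{Z_n}=\delta_{x_n}$. So $\delta_{x_n}\mapsto1_{Z_n}$ extends to an operator $U$ with $\|U\|\le D$ and $VU=\mathrm{id}$.
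\end{proof}

\section{Bounded Turning Trees}\label{S:trees}

Herron and Meyer \cite{HM} describe a bounded turning arc by a hierarchy of subarcs. We build a similar hierarchy on a tree, working from fine scales to coarse ones. Whether a vertex is a subdivision point will depend only on its path to the root. For this reason the branching of the tree plays no role.

\subsection{Pieces}
Fix a labelled tree, and contract the edges whose endpoints have equal labels. Embed the labels isometrically in a normed space, and rescale so that all edges have length at least $1$. Then subdivide the edges along straight segments so that all lengths lie in $[1,2]$. Since taking convex hulls preserves diameters, $\rho$ changes only by the scaling factor on the original vertices.

Choose a root, thought of as the top of the tree. A path $[x,y]$ is \emph{vertical} if $x$ lies above $y$, that is, on the path from the root to $y$.

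We define sets of vertices $V_0\supset V_1\supset\cdots$, all containing the root. A \emph{$k$-piece} is a nontrivial vertical path $[s,v]$ with $s\in V_k$ and no interior vertex in $V_k$. It is \emph{complete} if $v\in V_k$. Let $V_0$ consist of all vertices. Given $V_{k-1}$, we define $V_k$ from the root downwards. Let $v\in V_{k-1}$, and let $s$ be the last vertex of $V_k$ strictly above $v$. We put $v$ in $V_k$ if and only if
\begin{itemize}
\item $[s,v]$ consists of an even number $N\ge4$ of $(k-1)$-pieces, and
\item $\rho(s,v)\ge4^k$.
\end{itemize}

For $k\ge1$, every edge $e$ is the last edge of a unique $k$-piece. Let $n_k(e)$ be the number of $(k-1)$-pieces into which the vertices of $V_{k-1}$ divide that piece. Then $n_k(e)=1$ for large $k$. The \emph{level} $\kappa(e)$ is the least $k$ with $n_k(e)>4$, or $\infty$ if there is none.

\begin{lemma}\label{L:pieces}
Let $[s,v]$ be a $k$-piece.
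\begin{enumerate}
\item $\rho(s,v)\le2\cdot4^k$, and $\rho(s,v)\ge4^k$ if the piece is complete.
\item The map $e\mapsto(n_1(e),\dots,n_k(e))$ sends the edges of $[s,v]$ of level greater than $k$ injectively into $\{1,2,3,4\}^k$. It is onto if the piece is complete.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being clear. The lower bound in (1) holds by definition. Suppose $[s,v]$ consists of $N$ pieces of order $k-1$. If $N\le4$, the upper bound follows from the triangle inequality. Otherwise let $N'\ge4$ be the largest even number below $N$, and let $w$ be the end of the $N'$th piece. Since $w\notin V_k$, we have $\rho(s,w)<4^k$, and so $\rho(s,v)\le4^k+2\cdot2\cdot4^{k-1}$. For (2), apply the inductive hypothesis to the first $\min\{N,4\}$ pieces.
\end{proof}

We will often use that a vertical path containing no complete $k$-piece is covered by two $k$-pieces. By (1), this applies whenever its endpoints satisfy $\rho<4^k$.

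\subsection{Random Tree Metrics}
The next construction replaces long detours by shortcuts and deletes a random edge from each detour. This idea is used for outerplanar graphs in \cite{GNRS}.

\begin{proposition}\label{P:straighten}
The vertex set of every labelled tree carries a random tree pseudometric $\tau$ with $\tau\ge\rho$ and $\E\tau\le1728\rho$.
\end{proposition}

\begin{proof}
Choose $\theta_1,\theta_2,\dots$ independently and uniformly from $\{1,2,3,4\}$. An edge $e$ of finite level $k$ is \emph{deleted} if $n_j(e)=\theta_j$ for all $j<k$. This has probability $4^{1-k}$. By Lemma \ref{L:pieces}(2),
\begin{equation}\label{E:sure}
\begin{gathered}
\text{every complete $(k-1)$-piece on which $n_k>4$}\\
\text{contains a deleted edge of level $k$.}
\end{gathered}
\end{equation}
Call the lower endpoint of a deleted edge of level $k$ a \emph{$k$-mark}. Let $W_k$ consist of $V_k$ together with all $j$-marks for $j>k$, so that $W_k\subset W_{k-1}$. Give each $k$-mark a new parent, namely the last vertex of $W_k$ strictly above it. All other vertices keep their parents. In the resulting tree, give each edge $uv$ the length $\rho(u,v)$, and let $\tau$ be the path metric. Then $\tau\ge\rho$. The notation $[u,v]$ continues to refer to the original tree.

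\begin{claim*}
Let $[u,v]$ be a vertical path inside a $k$-piece, with $u\in W_k$ and with no deleted edge of level greater than $k$. Then $\tau(u,v)\le8\cdot4^k$. If $[u,v]$ is a complete $k$-piece, then $\tau(u,v)\le4\cdot4^k$.
\end{claim*}

This is clear for $k=0$. Let $k\ge1$, and suppose first that $[u,v]$ has no deleted edge of level $k$. Divide it at the vertices of $V_{k-1}$. The inductive hypothesis applies to each part. By \eqref{E:sure}, at most four parts are complete $(k-1)$-pieces, and there are at most two other parts. Hence $\tau(u,v)\le(4\cdot4+2\cdot8)4^{k-1}=8\cdot4^k$. If $[u,v]$ is complete, there are no other parts, and we get $4\cdot4^k$.

Otherwise, let $w\neq u$ be the last $k$-mark on $[u,v]$. Its new parent is $u$, so $\tau(u,w)\le2\cdot4^k$. We have $w\in W_{k-1}$ and $n_k>4$ on $[w,v]$. By \eqref{E:sure}, the path $[w,v]$ contains no complete $(k-1)$-piece. It therefore has at most two parts, and $\tau(u,v)\le2\cdot4^k+16\cdot4^{k-1}$. If $[u,v]$ is complete, then by \eqref{E:sure} its last $(k-1)$-piece contains $w$. There is then at most one part, and $\tau(u,v)\le4\cdot4^k$. This proves the claim.

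Now let $[x,y]$ be a nontrivial vertical path, and let $k$ be least with $\rho(x,y)<4^k$. Thus $4^k\le4\rho(x,y)$. Let $j$ be the maximum of $k$ and the levels of the deleted edges of $[x,y]$. Let $u$ be the last vertex of $W_j$ at or above $x$. The claim applies to $[u,x]$. It also applies to the at most two parts into which $V_j$ divides $[u,y]$. Hence $\tau(x,y)\le24\cdot4^j$.

By Lemma \ref{L:pieces}(2), at most $2\cdot4^k$ edges of $[x,y]$ have level greater than $k$. Therefore
\[
\E\,4^j\le4^k+\sum_{e\subset[x,y],\ k<\kappa(e)<\infty}4^{1-\kappa(e)}4^{\kappa(e)}\le9\cdot4^k.
\]
This gives $\E\tau(x,y)\le864\rho(x,y)$. An arbitrary path is a union of two vertical ones, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:trees}]
Proposition \ref{P:straighten} and \eqref{E:full} give $\STD(T)\le1728B$. The statements about $\F(T)$ follow from Proposition \ref{P:easy} and Theorem \ref{T:Gartland}.

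For optimality we may assume that $B$ is large. Take a cubic expander $G$ on $n$ vertices with $\diam G+1\le B\lesssim\log n$, and view its edges as unit segments. Let $T$ be the union of the edges of a spanning tree, with the metric inherited from $G$. Two points of $T$ at distance less than $1$ are joined by a geodesic inside $T$, and $\diam T\le B$. So $T$ is $B$-bounded turning. It contains the vertex set of $G$, whose $L^1$-distortion is $\gtrsim\log n$ by \cite{LLR}. Hence $\STD(T)\gtrsim\fac(T)\gtrsim B$.
\end{proof}

\subsection{Lipschitz Light Maps}
We now fold the pieces onto the line, as is done for arcs in \cite{Freeman}.

\begin{lemma}\label{L:fold}
There is a function $f$ on the vertices of the subdivided tree such that, for all $x,y$,
\[
|f(x)-f(y)|\le16\rho(x,y)\quad\text{and}\quad\rho(x,y)\le32\diam f([x,y]).
\]
\end{lemma}

\begin{proof}
Let $\sigma(n)=-1$ if $n$ is odd and greater than $4$, and $\sigma(n)=1$ otherwise. Let $f$ vanish at the root and change by $\prod_{j\ge1}\sigma(n_j(e))$ as we descend an edge $e$.

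On a $k$-piece $[s,v]$, the sign $\eta=\prod_{j>k}\sigma(n_j)$ is constant. Its $(k-1)$-pieces have signs $\eta$ times $+,+,+,+,-,+,-,+,\dots$. By induction, $\eta(f-f(s))$ takes values in $[0,4^k]$ on the piece. If the piece is complete, then $N\ge4$ is even, so the value at $v$ is $4^k$.

Let $[x,y]$ be a nontrivial vertical path. If $k$ is least with $\rho(x,y)<4^k$, then two $k$-pieces cover the path, so $|f(x)-f(y)|\le2\cdot4^k\le8\rho(x,y)$. If instead $k$ is least with $\diam f([x,y])<4^k$, then the path contains no complete $k$-piece, so $\rho(x,y)\le4\cdot4^k\le16\diam f([x,y])$. For general paths the constants double.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dim}]
Let $A\subset T$ be full. Apply Lemma \ref{L:fold}, undo the scaling, and restrict to $A$. By \eqref{E:full} and McShane's theorem, the restriction extends to a $16B$-Lipschitz function $f_A$ on $T$, which we normalize to vanish at a fixed point. For $x,y\in A$,
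\[
d(x,y)\le32\big(\diam f_A([x,y])+32\,m_A(x,y)\big),
\]
where $m_A(x,y)$ is the largest distance between consecutive points of $A$ on $[x,y]$.

Direct the full sets by inclusion. Then $m_A(x,y)\to0$. A subnet of $(f_A)$ converges pointwise, hence uniformly on each arc, to a $16B$-Lipschitz function $f$. The limit satisfies $d(x,y)\le32\diam f([x,y])$.

Suppose that $\diam E\le r$ and that $(z_i)$ is an $r$-chain in $f^{-1}(E)$ from $x$ to $y$. Then $[x,y]\subset\bigcup_i[z_i,z_{i+1}]$, and each of these arcs has diameter at most $Br$. So $f([x,y])$ lies within $16B^2r$ of $E$, and $d(x,y)\le32(1+32B^2)r$. The Lipschitz dimension is not $0$ because $T$ contains an arc.
\end{proof}

\section{From $L^1$-Factorizations to Trees}\label{S:cuts}

\subsection{Located Cuts}
An embedding of a metric space into $L^1$ is given by a measure on cuts. We will see that a factorization of $\F(X)$ also assigns a location to each cut.

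\begin{definition}\label{D:system}
Let $X$ be a finite metric space. A \emph{located cut} is a pair $\omega=(S_\omega,p_\omega)$ with $S_\omega\subset X$ and $p_\omega\in X$. It \emph{separates} two points if exactly one of them lies in $S_\omega$. For $K\ge1$, a \emph{$K$-system} is a finite measure $\mu$ on the located cuts such that, for all $x,y\in X$ and $0<s\le d(x,y)$,
\begin{align}
\mu\{\omega:\omega\text{ separates }x,y\}&\le K\,d(x,y),\label{E:C1}\\
\mu\{\omega:\omega\text{ separates }x,y\text{ and }d(x,p_\omega)\le s\}&\ge s.\label{E:C2}
\end{align}
\end{definition}

\begin{lemma}\label{L:system}
If $Y$ is a metric space with $\fac(Y)<K$, then every finite $X\subset Y$ carries an $8K$-system.
\end{lemma}

\begin{proof}
Take $U,V$ with $VU=\mathrm{id}$, $\|U\|\le K$ and $\|V\|\le1$. Choose unit vectors $b_j$ as in Section 2.1 whose span contains $U\delta_x$ for all $x\in X$. Write $U\delta_x=\sum_j\varphi_j(x)b_j$ and $e_j=Vb_j$. For $x,y\in X$,
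\[
\delta_x-\delta_y=\sum_j(\varphi_j(x)-\varphi_j(y))e_j,\qquad\sum_j|\varphi_j(x)-\varphi_j(y)|\le2Kd(x,y).
\]
Expand $e_j$ as in \eqref{E:molecules}, and spread the mass $a_n$ uniformly over the segment $[\delta_{u_n},\delta_{v_n}]\subset\F(Y)$. Push the resulting measure to $X$ by a Borel nearest-point map. This gives a measure $\pi_j$ on $X$ of mass at most $2$.

Fix $x,y\in X$ and $0<s\le d(x,y)$, and let $f(w)=\min\{\|w-\delta_x\|,s/2\}$ for $w\in\F(Y)$. This function is $1$-Lipschitz, and it is constant outside the ball of radius $s/2$ about $\delta_x$. The nearest-point map sends that ball into the closed ball $B(x,s)$. Let $\tilde f(z)=f(\delta_z)-f(0)$ for $z\in Y$. Integrating the derivative of $f$ along the segments gives $|\langle\tilde f,e_j\rangle|\le\pi_j(B(x,s))$. Hence
\[
\frac s2=\tilde f(y)-\tilde f(x)\le\sum_j|\varphi_j(x)-\varphi_j(y)|\,\pi_j(B(x,s)).
\]
Let $\mu_j$ be the image of $d\theta\otimes\pi_j$, for $\theta\in[\min\varphi_j,\max\varphi_j]$, under the map $(\theta,p)\mapsto(\{\varphi_j>\theta\},p)$. Then $\mu=2\sum_j\mu_j$ is an $8K$-system.
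\end{proof}

Most of the remainder of the section is devoted to the following theorem.

\begin{theorem}\label{T:cuts}
If a finite metric space $X$ carries a $K$-system, then there is a random labelled tree over $X$ with $\E\rho\lesssim K^3\log(2K)\,d$.
\end{theorem}

We will split $X$ repeatedly along random cuts, joining the two sides of each cut at its location. A pair $x,y$ that is separated by $\omega$ then makes a detour through $p_\omega$. This is cheap when $p_\omega$ is close to the pair compared with the current scale. The following quantities record the cost at each scale.

Fix a $K$-system $\mu$, and put
\[
\lambda=16K,\qquad\gamma=\frac1{96\log\lambda}.
\]
Note that $K^\gamma\lesssim1$ and $\gamma^{-\gamma}\lesssim1$. Given $x,y\in X$, write $r_\omega=\max\{d(x,p_\omega),d(y,p_\omega)\}$. For $k\in\mathbb Z$, define
\[
\chi_k(x,y)=\sum_{\substack{\omega\text{ separates }x,y\\ r_\omega\le2^{k+1}}}\Big(\frac{r_\omega}{2^k}\Big)^\gamma\mu(\omega),\qquad\Psi_k=\sum_{l\le k}\chi_l.
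\]
Summing a geometric series and using \eqref{E:C1}, we obtain
\begin{equation}\label{E:Psi}
\Psi_k\lesssim\gamma^{-1}K\,d.
\end{equation}
We always have $r_\omega\ge d(x,y)/2$. So \eqref{E:C2} with $s=d(x,y)$ gives
\begin{equation}\label{E:chi}
\chi_0(x,y)\ge\tfrac12d(x,y)^{1+\gamma}\qquad\text{if }d(x,y)\le1.
\end{equation}

\subsection{Gluing Along a List}
Let $A\subset X$. A \emph{list} is a finite sequence of entries $(C_1,q_1),\dots,(C_n,q_n)$ with $C_i\subset A$ and $q_i\in A$. Put $B_0=A$ and
\[
A_i=(B_{i-1}\cap C_i)\cup\{q_i\},\quad B_i=(B_{i-1}\setminus C_i)\cup\{q_i\},\quad A_{n+1}=B_n.
\]
We call $A_1,\dots,A_{n+1}$ the \emph{parts} of the list. For $x\in A$, let $j(x)$ be the first $i$ with $x\in C_i$, or $n+1$ if there is none. Then $x\in A_{j(x)}$.

Suppose we are given labelled trees over the parts, with metrics $\rho_i$. For $i=n,\dots,1$, form a tree for $B_{i-1}$ from the trees for $A_i$ and $B_i$ by identifying their distinguished vertices for $q_i$. A point of $B_{i-1}$ keeps its vertex from the first tree if it lies in $C_i$, and from the second tree otherwise. The result is a labelled tree over $A$ with the following properties.
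\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} If $j(x)=j(y)=j$, then $\rho(x,y)=\rho_j(x,y)$.
\item\label{G2} If $i=j(y)<j(x)$ and none of $C_{i+1},\dots,C_n$ separates $x$ from $q_i$, then $q_i\in A_{j(x)}$ and $\rho(x,y)\le\rho_i(y,q_i)+\rho_{j(x)}(q_i,x)$.
\end{enumerate}
In all cases $\rho\le\diam A$.

\subsection{Two Random Lists}
Fix $A\subset X$ with $\diam A\le1$ and a \emph{center} $c\in A$. Let $\Omega$ be the set of located cuts with $\dist(p_\omega,A)\le1$. For $\omega\in\Omega$, let $C_\omega$ be the set of points of $A$ that $\omega$ separates from $c$. We say that $\omega$ \emph{captures} these points. Let $q_\omega\in A$ be a point nearest to $p_\omega$, so that
\begin{equation}\label{E:q}
d(x,q_\omega)\le2d(x,p_\omega)\qquad(x\in A).
\end{equation}

We want to isolate a ball about $c$. Cutting directly along a sphere, as in \cite{Bartal}, would cost a fixed amount at every scale. We therefore first capture the points near the sphere with located cuts.

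Let $u_i=\lambda^{-i}$ for $i\ge0$, so that $u_i^{3\gamma}=e^{-i/32}$. Choose independently a uniform radius $t\in[\frac18,\frac14]$ and Poisson processes $\Pi_i$ on $\Omega$ of intensity $\mu/u_i$. We refer to $\Pi_i$ as \emph{round $i$}. Set
\[
L_i=\{a\in A:|d(a,c)-t|\le u_i\}.
\]
We define two notions by induction on $i$. A point of $A$ \emph{survives $i$ rounds} if it is captured by no accepted cut of rounds $0,\dots,i-1$. A cut $\omega\in\Pi_i$ is \emph{accepted} if $q_\omega\in L_i$ and $q_\omega$ survives $i$ rounds. In particular, all of $\Pi_0$ is accepted.

\begin{lemma}\label{L:survive}
For every value of $t$, every $n\ge0$ and every $y\in L_n$,
\[
\P(y\text{ survives }n\text{ rounds}\mid t)\le e^{-n/32}.
\]
\end{lemma}

\begin{proof}
Fix $t$, and assume $n\ge1$, so that $d(y,c)\ge1/16$. For $i<n$, let $N_i$ be the set of cuts that capture $y$ and satisfy $d(y,p_\omega)\le u_i/16$. By \eqref{E:C2}, we have $\mu(N_i)\ge u_i/16$. By \eqref{E:q}, each $\omega\in N_i$ has $d(y,q_\omega)\le u_i/8$, and hence $q_\omega\in L_i$.

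Split $\Pi_j$ into the cuts $\Pi_j''$ that capture $y$ and the remaining cuts $\Pi_j'$. All these processes are independent. For $j<i<n$, let $\xi_{ij}\in[0,1]$ be the $\mu$-proportion of those $\omega\in N_i$ for which $q_\omega$ is captured by some cut of $\Pi_j'$. Such a cut separates $q_\omega$ from $y$. Thus \eqref{E:C1} gives
\[
\E\xi_{ij}\le\frac{Ku_i}{8u_j}\le\frac{16^{\,j-i}}8.
\]
The sums $Y_j=\sum_{j<i<n}\xi_{ij}$ are independent, because $Y_j$ depends only on $\Pi_j'$. Adding the terms of $Y_j$ one at a time, and using $\xi_{ij}\le1$, we find
\[
\E e^{Y_j/16}\le1+\frac1{16}\sum_{m\ge1}e^{m/16}\,\frac{16^{-m}}8\le e^{1/32}.
\]

Let $G_i$ be the set of $\omega\in N_i$ for which $q_\omega$ is captured by no cut of $\Pi_0',\dots,\Pi_{i-1}'$. Then $\mu(G_i)/u_i\ge\frac1{16}(1-\sum_{j<i}\xi_{ij})$. Suppose that $y$ survives $n$ rounds. Then every accepted cut of these rounds belongs to some $\Pi_j'$. Consequently $\Pi_i''$ has no point in $G_i$ for any $i<n$, since such a point would be accepted. Conditioning on the processes $\Pi_j'$, we bound the probability of survival by
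\[
\E\exp\Big(-\sum_{i<n}\frac{\mu(G_i)}{u_i}\Big)\le e^{-n/16}\prod_{j<n}\E e^{Y_j/16}\le e^{-n/32}.\qedhere
\]
\end{proof}

Acceptance in round $i$ is decided by $t$ and the earlier rounds, and $\P(q_\omega\in L_i)\le16u_i$. Lemma \ref{L:survive} therefore gives
\begin{equation}\label{E:rate}
\E\,\#\{\text{accepted copies of $\omega$ in round }i\}\le16e^{-i/32}\mu(\omega).
\end{equation}
Summed over all rounds, this is at most $600\mu(\omega)$. In particular, almost surely only finitely many cuts are accepted.

We now form two lists, with an entry $(C_\omega,q_\omega)$ for each cut used.
\begin{itemize}
\item The \emph{short list} consists of the cuts of $\Pi_0$ in uniformly random order.
\item The \emph{long list} consists of all accepted cuts, \emph{in order of decreasing round}, followed by the \emph{ball entry} $(\{a\in A:d(a,c)>t\},c)$.
\end{itemize}
The order of the long list is important: a cut is never followed by cuts whose acceptance it has influenced. The last part of the long list lies in $B(c,t)$, so it has diameter at most $1/2$.

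\begin{lemma}\label{L:cost}
Let $M\ge1$. Take either list, and suppose that, conditionally on the list and on the variables defining it, each part is given a random labelled tree with $\E\rho_i\le Md$. Then the glued tree satisfies
\[
\E\big[\rho(x,y)\,1_{\{j(x)\ne j(y)\}}\big]\lesssim M^\gamma\chi_0(x,y)\qquad(x,y\in A).
\]
\end{lemma}

\begin{proof}
We treat the long list. For the short list the argument is the same, with only round $0$ and no ball entry. If $j(x)\ne j(y)$, call the entry numbered $\min\{j(x),j(y)\}$ \emph{responsible}. It separates $x$ from $y$. Recall that $\rho\le1$.

Suppose the ball entry is responsible. Then $x$ survives all rounds, and $t$ lies between $d(x,c)$ and $d(y,c)$. Choose $n$ with $u_{n+1}<d(x,y)\le u_n$, so that $x\in L_n$ for these values of $t$. By Lemma \ref{L:survive}, this event has probability at most
\[
8d(x,y)e^{-n/32}\lesssim d(x,y)^{1+3\gamma}\lesssim\chi_0(x,y),
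\]
where the last step uses \eqref{E:chi}.

Now fix $\omega\in\Omega$ separating $x$ from $y$, and write $r=r_\omega\le2$ and $q=q_\omega$. By \eqref{E:q}, both $x$ and $y$ are within $2r$ of $q$. Let $I_\omega$ be the contribution to the expectation from the event that a copy of $\omega$ is responsible. By \eqref{E:rate}, we have $I_\omega\lesssim\mu(\omega)$. To improve this, we distinguish three kinds of copies.

\emph{Late copies} are those in rounds with $u_i\le r^{1/3}$. By \eqref{E:rate}, the expected number of accepted late copies is at most
\[
16\mu(\omega)\sum_{u_i\le r^{1/3}}u_i^{3\gamma}\lesssim r^\gamma\mu(\omega).
\]

\emph{Disturbed copies} are those in a round with $u_i>r^{1/3}$ for which $q$ is separated from $x$ or from $y$ by the ball entry or by another point of $\Pi_0,\dots,\Pi_i$. Here we count all Poisson points, accepted or not. By the Mecke formula and \eqref{E:C1}, the expected number of disturbed copies is at most
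\[
\sum_{u_i>r^{1/3}}\frac{\mu(\omega)}{u_i}\Big(32r+4Kr\sum_{j\le i}\frac1{u_j}\Big)\lesssim Kr^{1/3}\mu(\omega).
\]

Finally, suppose that the responsible copy is in round $i$ and is neither late nor disturbed. Every later entry is the ball entry or comes from a round $j\le i$. So \ref{G2} applies, and the conditional expectation of $\rho(x,y)$ is at most $4Mr$. By \eqref{E:rate}, such copies contribute $\lesssim Mr\mu(\omega)$.

Since $\min\{1,a\}\le a^\beta$ for $0<\beta\le1$, we conclude that
\begin{align*}
I_\omega&\lesssim\min\{1,\ r^\gamma+Kr^{1/3}+Mr\}\,\mu(\omega)\\
&\le(1+K^{3\gamma}+M^\gamma)\,r^\gamma\mu(\omega)\lesssim M^\gamma r^\gamma\mu(\omega).
\end{align*}
Summing over $\omega$ completes the proof.
\end{proof}

\subsection{Induction on Scales}
The long list brings a point into a smaller part only if the point is near the center. The short list is used to arrange this. It assigns each point to the first cut that captures it, as in the rounding scheme of \cite{KT}.

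\begin{proof}[Proof of Theorem \ref{T:cuts}]
Let $\Lambda=C_2K^2$, where $C_2\ge1$ is an absolute constant to be chosen. We prove the following statement by induction on $k$:
\begin{itemize}
\item[$(*_k)$] Over every nonempty $A\subset X$ with $\diam A\le2^k$ there is a random labelled tree with $\E\rho\le\Lambda\Psi_k$.
\end{itemize}
Together with \eqref{E:Psi}, this gives the theorem. For very negative $k$, the set $A$ is a single point and $(*_k)$ is trivial. Assume $(*_{k-1})$. Multiplying $d$ and $\mu$ by $2^{-k}$, we may suppose that $k=0$.

Let $b\ge0$ be the least number such that over every nonempty $A$ with $\diam A\le1$ there is a random labelled tree with
\begin{equation}\label{E:b}
\E\rho\le\Lambda\Psi_{-1}+b\chi_0.
\end{equation}
Such a number exists by \eqref{E:chi}, and the minimum is attained because there are finitely many sets $A$ and metrics $\rho$. We must show that $b\le\Lambda$, so suppose that $b>\Lambda$. By \eqref{E:Psi}, the trees in \eqref{E:b} satisfy $\E\rho\le Md$ with $M\lesssim bK/\gamma$, and then $M^\gamma\lesssim b^\gamma$. Put $\eps=1/(1200K)$.

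\emph{Step 1: Points near a given center.} Fix $A$ with $\diam A\le1$ and $c\in A$, and take the long list. On its last part use a tree given by $(*_{-1})$. On the other parts use trees satisfying \eqref{E:b}.

Suppose $d(x,c)\le\eps$. By \eqref{E:C1} and \eqref{E:rate}, the probability that an accepted cut captures $x$ is at most $600K\eps=1/2$. The ball entry does not contain $x$. So $j(x)$ is the index of the last part with probability at least $1/2$. By \ref{G1} and Lemma \ref{L:cost}, for all $x,y\in A$,
\begin{equation}\label{E:centered}
\E\rho(x,y)\le\Lambda\Psi_{-1}(x,y)+\Big(b-\frac b2\,1_{\{d(x,c)\le\eps\}}+C_1b^\gamma\Big)\chi_0(x,y),
\end{equation}
with $C_1$ absolute. These trees again satisfy $\E\rho\lesssim(bK/\gamma)\,d$.

\emph{Step 2: Choosing the centers.} Fix $A$ with $\diam A\le1$ and any $c\in A$, and take the short list. Give the part $A_i$ the center $q_i$ for $i\le n$, and give the last part the center $c$. On each part use the tree from Step 1 for that center.

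We claim that each $x\in A$ is within $\eps$ of the center of $A_{j(x)}$ with probability at least $\eps/(4K)$. If $d(x,c)\le\eps$, then $x$ is not captured with probability at least $1-K\eps\geq 1/2$, which suffices. Otherwise, the cuts capturing $x$ have total mass $m\le K$. By \eqref{E:C2} and \eqref{E:q}, those among them with $d(x,q_\omega)\le\eps$ have mass at least $\eps/2$. So there is a first cut capturing $x$, and it is of this kind, with probability at least
\[
\frac\eps2\cdot\frac{1-e^{-m}}m\ge\frac\eps2\cdot\frac{1-e^{-K}}K\ge\frac\eps{4K}.
\]
This proves the claim.

By \ref{G1}, \eqref{E:centered} and Lemma \ref{L:cost}, the glued tree satisfies
\[
\E\rho\le\Lambda\Psi_{-1}+\Big(b-\frac{\eps b}{8K}+C_1'b^\gamma\Big)\chi_0,
\]
with $C_1'$ absolute. Since $A$ was arbitrary, the minimality of $b$ forces $\eps b/(8K)\le C_1'b^\gamma$. Hence $b\lesssim K^{2/(1-\gamma)}\lesssim K^2$, with an implied constant independent of $C_2$. For large $C_2$ this contradicts $b>\Lambda$.
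\end{proof}

\subsection{Proofs of the Main Results}
\begin{proof}[Proof of Theorem \ref{T:main}]
The first inequality in \eqref{E:main} is Proposition \ref{P:easy}. For the second, let $K>\fac(X)$ and let $A\subset X$ be finite. Lemma \ref{L:system} and Theorem \ref{T:cuts} give a random labelled tree over $A$ with $\E\rho\lesssim K^3\log(2K)\,d$. Conditionally on this tree, apply Proposition \ref{P:straighten}. We obtain a random tree pseudometric $\tau\ge\rho\ge d$ on $A$ with $\E\tau\lesssim K^3\log(2K)\,d$.

This proves \eqref{E:main}, and with it the equivalence of (2) and (3). Clearly (1) implies (2), and the converse is Theorem \ref{T:Gartland}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:stable}]
The space $X$ is separable, and $\STD(X)<\infty$ by Theorem \ref{T:main}. This condition passes to subsets, which gives (1).

For (2), let $\tau$ be a random tree pseudometric on a finite subset with $\tau\ge d$ and $\E\tau\le Dd$. By Carath\'eodory's theorem we may assume that it takes finitely many values. Concavity gives $\E[\psi\circ\tau]\le D\,\psi\circ d$. Composing the metric of an $\R$-tree with $\psi$ produces a $1$-bounded turning tree. Hence Theorem \ref{T:trees} shows that $\STD(X,\psi\circ d)\lesssim D$, and Theorem \ref{T:main} applies.
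\end{proof}

\section{Open Questions}

Theorem \ref{T:main} decides when $\F(X)$ is isomorphic to an $L^1$-space. It does not decide when $\F(X)$ merely embeds into one, because Lemma \ref{L:system} uses the left inverse $V$ to locate the cuts. We were unable to settle the following problem, which is a qualitative form of a question in \cite{GORY}.

\begin{question}
If $\F(X)$ is isomorphic to a subspace of an $L^1$-space, must $X$ embed stochastically into trees?
\end{question}

By Theorem \ref{T:main}, a separable counterexample would have a free space that embeds into $L^1$ but has no complemented copy there. We also have no reason to believe that the exponent in \eqref{E:main} is sharp.

\begin{question}
Is $\STD(X)\lesssim\fac(X)$ for every finite metric space $X$?
\end{question}

\end{document}
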